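# The sharp moment condition for the Poisson boundary of free metabelian and lamplighter groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Vershik described the Poisson boundary of simple random walk on the free metabelian group of rank $d\ge3$ as a space of limit flows. We prove that this description holds for every adapted measure with a finite moment of order $2d/(3d-2)$, with no entropy assumption. The exponent is optimal: there is a measure with all smaller moments finite whose flows converge but do not give the whole boundary. Both results also hold for wreath products $A\wr\mathbb Z^d$. For free solvable groups of derived length at least four, a finite moment of any positive order suffices.

## 1. Introduction

### Setting

The wreath product $A\wr B$ consists of pairs $(\varphi,x)$, where $x\in B$ and $\varphi:B\to A$ is a finitely supported *configuration*. The product is
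$$(\varphi,x)(\psi,y)=(\varphi\cdot\psi(x^{-1}\,\cdot),\,xy).$$
The first coordinate of this formula also defines an action on $A^B$. We write $\pi$ for the projection to $B$.

Let $S_{d,\ell}=F_d/F_d^{(\ell)}$ be the free solvable group of rank $d$ and derived length $\ell$. Thus $S_{d,1}=\mathbb Z^d$, and $S_{d,2}$ is the free metabelian group. A word representing $g\in S_{d,\ell}$ traces a path in the Cayley graph of $B=S_{d,\ell-1}$. Its *flow* $\varphi_g:B\to\mathbb Z^d$ records the net numbers of traversals of the $d$ edges leaving each vertex. The map $g\mapsto(\varphi_g,\pi(g))$ is the Magnus embedding $S_{d,\ell}\hookrightarrow\mathbb Z^d\wr B$ [M, V]. So flows are a special case of configurations.

Let $g_1,g_2,\dots$ be independent with law $\mu$, and put $w_n=g_1\cdots g_n=(\varphi_n,X_n)$. The configurations *stabilize* if almost surely each $\varphi_n(x)$ is eventually constant. We then denote the limit configuration by $\xi$.

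We say that **$\xi$ is the Poisson boundary** if it generates the invariant $\sigma$-field of $(w_n)$ modulo null sets. Equivalently, every bounded $\mu$-harmonic function on the monoid generated by $\operatorname{supp}\mu$ has the form $g\mapsto\mathbb E f(g\xi)$, with $f$ bounded and measurable.

The measure $\mu$ is *adapted* if its support generates the group. It has a *finite $\alpha$-moment* if $\sum_g\mu(g)|g|^\alpha<\infty$, where $|g|$ is the word length.

### Previous results

The main theorem of Vershik [V] states, with a sketch of proof, that $\xi$ is the Poisson boundary of simple random walk on $S_{d,2}$ for $d\ge3$. The corresponding question for lamplighter groups goes back to Kaimanovich and Vershik [KV].

Erschler [E] proved the identification for $d\ge5$ under a finite third moment. Lyons and Peres [LP] proved it for $d\ge3$ under a finite second moment.

The strongest previous result is due to Frisch and Silva [FS]. If $\mu$ has finite entropy and the configurations stabilize, then $\xi$ together with the Poisson boundary of $(X_n)$ is the Poisson boundary. They also show that $\xi$ alone suffices for adapted measures with a **finite first moment** on $A\wr\mathbb Z^d$, $d\ge3$, and on $S_{d,\ell}$, where $d,\ell\ge2$ and $\max(d,\ell)\ge3$.

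All these results concern measures of finite entropy. Forghani and Tiozzo [FT] treated infinite entropy on free semigroups, under a logarithmic moment. In the negative direction, the stopping-time construction of Chawla and Frisch [CF] implies that stabilization alone does not make $\xi$ the Poisson boundary. Their theorem gives no moment bound.

### New results

For $d\ge3$ put
$$\alpha_d=\frac{2d}{3d-2}.$$
Thus $\alpha_3=6/7$, $\alpha_4=4/5$, and $\alpha_d$ decreases to $2/3$. In Theorems A and B, $d\ge3$ and $G$ is either $S_{d,2}$ or $A\wr\mathbb Z^d$, with $A$ nontrivial and finitely generated.

**Theorem A.** *Let $\mu$ be a probability measure on $G$ with a finite $\alpha_d$-moment, such that $\pi(\operatorname{supp}\mu)$ spans $\mathbb R^d$. Then the configurations stabilize and $\xi$ is the Poisson boundary.*

**Theorem B.** *There is a probability measure on $G$ whose support generates $G$ as a semigroup, which has a finite $\alpha$-moment for every $\alpha<\alpha_d$, and for which the configurations stabilize but $\xi$ is not the Poisson boundary.*

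**Theorem C.** *Let $\mu$ be an adapted probability measure on $S_{d,\ell}$. Suppose that either*

1. *$\ell=3$, $d\ge3$, and $\mu$ has a finite $2/d$-moment; or*
2. *$\ell\ge4$, $d\ge2$, and $\mu$ has a finite $\alpha$-moment for some $\alpha>0$.*

*Then the flows stabilize and $\xi$ is the Poisson boundary.*

Theorems A and C cover measures of infinite entropy. For example, let $u_j$ be uniform on the ball of radius $2^j$. The symmetric measure $\sum_{j\ge1}2^{-j}u_j$ has all moments of order less than one. Its entropy is infinite, by concavity and exponential growth.

Theorems A and B determine the optimal moment hypothesis in Vershik's theorem. They do not subsume the finite-entropy theorem of [FS], which has no moment hypothesis. We do not claim that $2/d$ is optimal in Theorem C, and we do not treat $S_{2,2}$ or $S_{2,3}$.

The exponent comes from the travelling salesman problem. A tour through $n$ scattered points in a cube of side $\sqrt n$ has length about $n^{3/2-1/d}=n^{1/\alpha_d}$. If longer steps occur by time $n$, the past and future can be interleaved so finely that separating them costs more than $n$ bits.

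Throughout, $c$ and $C$ denote positive constants that may change from line to line.

## 2. A maximality criterion without finite entropy

For measures of finite entropy, the next statement is Kaimanovich's criterion [K]; see also [LP, §2]. We remove the entropy assumption by applying the ergodic theorem to the ratio of the two Radon–Nikodym cocycles. Neither logarithm needs to be integrable on its own.

**Proposition 1.** *Suppose that the configurations stabilize. Suppose also that for every $\varepsilon>0$ there are sets $Q_n(\xi)$ of group elements, depending measurably on $\xi$, such that*
$$|Q_n(\xi)|\le e^{\varepsilon n}\ \text{ for large }n,\qquad \limsup_n\mathbb P(w_n\in Q_n(\xi))>0.$$
*Then $\xi$ is the Poisson boundary.*

*Proof.* Let $\zeta$ be the point of the Poisson boundary determined by the path, so that $\xi$ is a function of $\zeta$. Let $U$ be the shift of the increments. Each $Z\in\{\zeta,\xi\}$ satisfies $Z=w_n\cdot(Z\circ U^n)$, where $Z\circ U^n$ is independent of $g_1,\dots,g_n$. Writing $\nu_Z$ for the law of $Z$, we get, for $h_i\in\operatorname{supp}\mu$,
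$$\mathbb P(g_1=h_1,\dots,g_n=h_n\mid Z)=\mu(h_1)\cdots\mu(h_n)\,\frac{d(h_1\cdots h_n\nu_Z)}{d\nu_Z}(Z).\tag{1}$$

Put $D_n^Z=\frac{d(w_n\nu_Z)}{d\nu_Z}(Z)$ and $p_n^Z(g)=\mathbb P(w_n=g\mid Z)$. Almost surely $0<D_n^Z<\infty$. By (1) and the chain rule,
$$p_n^Z(w_n)=\mu^{*n}(w_n)D_n^Z,\qquad D_n^Z=\prod_{j<n}D_1^Z\circ U^j.$$
So $I=\log(D_1^\zeta/D_1^\xi)$ satisfies
$$\sum_{j<n}I\circ U^j=\log\frac{p_n^\zeta(w_n)}{p_n^\xi(w_n)}\le-\log p_n^\xi(w_n).\tag{2}$$

Conditioning on $\zeta$ gives
$$\mathbb E e^{-I}=\mathbb E\sum_{g:\,p_1^\zeta(g)>0}p_1^\xi(g)\le1.$$
Hence the negative part of $I$ is integrable. Since $t+e^{-t}-1>0$ for $t\neq0$, we have $\delta:=\mathbb E I\in[0,\infty]$, and $\delta=0$ only if $I=0$ almost surely.

Suppose $\delta>0$, and choose $0<2\varepsilon<\delta$. The ergodic theorem applies also when $\delta=\infty$, so (2) gives $\mathbb P(p_n^\xi(w_n)>e^{-2\varepsilon n})\to0$. Therefore
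$$\mathbb P(w_n\in Q_n(\xi))\le o(1)+e^{\varepsilon n}e^{-2\varepsilon n}\to0,$$
a contradiction.

Thus $D_n^\zeta=D_n^\xi$ almost surely for all $n$. By (1), the conditional laws of $(g_1,\dots,g_n)$ given $\zeta$ and given $\xi$ agree on every atom of the first law. They are therefore equal. It follows that $\mathbb E[F\mid\zeta]=\mathbb E[F\mid\xi]$ for every bounded function $F$ of the increments. Taking $F$ to be a function of $\zeta$ finishes the proof. ∎

## 3. Preliminary estimates

Replacing $\mu$ by $(\mu+\delta_e)/2$ is a time change. It does not affect finiteness of moments, stabilization, the law of $\xi$, or the harmonic functions. **From now on we assume $\mu(e)>0$.**

We need the classical heat kernel bounds of Varopoulos. Since our measures need not be symmetric, we include the short proof by the method of [CS].

**Lemma 2.** *Let $\eta$ be an adapted probability measure on a finitely generated group $B$, with $\eta(e)>0$. If $B\cong\mathbb Z^d$, then $\|\eta^{*t}\|_\infty\le C(t+1)^{-d/2}$. If $B$ has exponential growth, then $\|\eta^{*t}\|_\infty\le Ce^{-ct^{1/3}}$.*

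*Proof.* Choose a finite generating set $S\subset\operatorname{supp}\eta$. Put $f=\eta^{*t}$, $f_g=f*\delta_g$, $u_t=\|f\|_2^2$, and $\omega=\max_{s\in S}\|f-f_s\|_2$. Then
$$u_{t+1}=u_t-\tfrac12\sum_{g,h}\eta(g)\eta(h)\|f_g-f_h\|_2^2\le u_t-c\omega^2.$$
Averaging $f_g$ over the ball of radius $r$, of cardinality $V(r)$, gives $\sqrt{u_t}\le r\omega+V(r)^{-1/2}$. Take the least $r$ with $V(r)\ge4/u_t$. We obtain $u_{t+1}\le(1-cr^{-2})u_t$.

In the first case $r\le Cu_t^{-1/d}$, so $u_t^{-2/d}$ increases by at least a fixed positive amount at each step. In the second case $r\le C\log(e/u_t)$, and the same holds for $\log^3(e/u_t)$. Finally, $\|\eta^{*(s+t)}\|_\infty\le\sqrt{u_su_t}$. ∎

Extend the increments to an independent sequence $(g_i)_{i\in\mathbb Z}$, with $w_0=e$ and $w_i=w_{i-1}g_i$. Fix a geodesic word for each group element. The word for $g_i$ gives a path from $w_{i-1}$ to $w_i$ with $L_i=|g_i|+1$ vertices. Its image $T_i$ in a quotient group $B$ is the *trace* of step $i$. When $B$ is the base group, step $i$ changes the configuration only on $T_i$. Write $L=L_1$.

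**Lemma 3.** *Suppose the projected walk on $B$ satisfies $\sup_x\mathbb P(X_t=x)\le C(t+1)^{-D}$ for $t\ge0$, where $D>1$. If $\mathbb E L^{1/D}<\infty$, then almost surely each point of $B$ lies in only finitely many of the traces $T_i$, $i\in\mathbb Z$.*

*Proof.* The increment $g_i$ is independent of $X_{i-1}$ if $i\ge1$, and of $X_i$ if $i\le0$. Hence
$$\sum_{i\in\mathbb Z}\mathbb P(x\in T_i)\le2\,\mathbb E\sum_{t\ge1}\min(1,CLt^{-D})\le C\,\mathbb E L^{1/D}<\infty.\qquad∎$$

In particular, over $\mathbb Z^d$ with $d\ge3$, a finite $2/d$-moment and the spanning condition imply stabilization. Note that $2/d<\alpha_d$.

## 4. Proof of Theorem A

The Magnus embedding is Lipschitz, so it suffices to treat $G=A\wr\mathbb Z^d$. As generators we use the unit moves in $\mathbb Z^d$ and finitely many *lamp letters*, which generate the copy of $A$ at the origin. Stabilization follows from Lemmas 2 and 3.

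As in [E, LP, FS], we recover $w_n$ from $\xi$ and a small amount of extra information. Here that information is a tree of dyadic cubes separating the past from the future.

Put $\beta=\frac12-\frac1d$ and $\gamma=1+\beta=1/\alpha_d$. Then
$$\beta+1<d/2,\qquad 2\beta+1-d/2=-(d-2)\beta.\tag{3}$$

### Truncation

Choose $K\ge1$ with $\sum_{u\ge1}\mathbb P(L>Ku^\gamma)\le1/4$. This is possible because the sum is at most $K^{-\alpha_d}\mathbb E L^{\alpha_d}$. The event
$$\Omega_n=\{L_{n+1-u}\le Ku^\gamma\text{ for }1\le u\le n\}\cap\{L_{n+v}\le Kv^\gamma\text{ for }v\ge1\}$$
has probability at least $1/2$.

Set $M(u)=\mathbb E[L;\,L\le Ku^\gamma]$. Since $\gamma(1-\alpha_d)=\beta$, dominated convergence gives
$$u^{-\beta}M(u)=\mathbb E\big[L^{\alpha_d}(L/u^\gamma)^{1-\alpha_d};\,L\le Ku^\gamma\big]\longrightarrow0.\tag{4}$$

Call $\bigcup_{1\le i\le n}T_i$ the *past* and $\bigcup_{j>n}T_j$ the *future*. Let $\Delta$ be the least power of two exceeding $Kn^{1+\gamma}$. On $\Omega_n$ the past lies in $[-\Delta,\Delta)^d$.

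A *dyadic cube* of side $r\in\{1,2,4,\dots,\Delta\}$ is a set $rz+\{0,\dots,r-1\}^d$ with $z\in\mathbb Z^d$. Call it *mixed* if it meets both the past and the future. Let $N_n$ be the total number of mixed cubes. Let $V_n$ be the number of lamp letters in the words for $g_1,\dots,g_n$ that are executed at sites of the future.

**Lemma 4.** $\mathbb E[N_n+V_n;\,\Omega_n]=o(n)$.

*Proof.* Fix a side $r$. Cut the path of each step $i$ into at most $1+L_i/r$ pieces, each consisting of at most $r$ consecutive vertices. A piece meets at most $2^d$ dyadic cubes of side $r$. Call two pieces *close* if their first vertices are at sup-distance at most $3r$. Pieces meeting a common cube of side $r$ are close.

Let $i=n+1-u$ and $j=n+v$. The displacement $X_{j-1}-X_i$ consists of $u+v-2$ steps and is independent of $(g_i,g_j)$. By Lemma 2, given $g_i$ and $g_j$, a specified piece of $T_i$ is close to a specified piece of $T_j$ with probability at most $Cr^d(u+v)^{-d/2}$.

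Suppose $r\le u^\beta$. By (3) and (4), the expected number on $\Omega_n$ of close pairs between $T_i$ and all future steps is at most
$$\begin{aligned}
C\sum_{v\ge1}\Big(1+\frac{M(u)}r\Big)\Big(1+\frac{M(v)}r\Big)\frac{r^d}{(u+v)^{d/2}}
&\le Cr^{d-2}u^\beta\sum_{v\ge1}(u+v)^{\beta-d/2}\\
&\le C\,(r/u^\beta)^{d-2}.
\end{aligned}\tag{5}$$
Taking $r=1$ gives
$$\mathbb E[V_n;\Omega_n]\le C\sum_{u\le n}u^{-(d-2)\beta}=o(n).$$

Now fix $\varepsilon\in(0,1)$. A mixed cube of side $r$ meets some $T_{n+1-u}$ with $1\le u\le n$. We count separately the cases $r\le\varepsilon u^\beta$ and $r>\varepsilon u^\beta$.

In the first case, summing (5) over dyadic $r$ and over $u$ gives a contribution of at most $C\varepsilon n$.

In the second case, for fixed $r$ the relevant $u$ form an initial interval. Their traces concatenate into one path. This path meets at most
$$2^d\Big(1+r^{-1}\sum_{u\le n:\ \varepsilon u^\beta<r}L_{n+1-u}\Big)$$
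cubes of side $r$. Summing over dyadic $r\le\Delta$ and adding the first case, we obtain
$$\mathbb E[N_n;\Omega_n]\le C\varepsilon n+C\log(n+1)+\frac C\varepsilon\sum_{u\le n}u^{-\beta}M(u),$$
with $C$ independent of $\varepsilon$. The last sum is $o(n)$ by (4). Since $\varepsilon$ is arbitrary, the lemma follows. ∎

### Encoding

Work on $\Omega_n$. Start with the $2^d$ dyadic cubes of side $\Delta$ that form $[-\Delta,\Delta)^d$. Repeatedly subdivide every mixed cube of side greater than one. The resulting forest has at most $2^d(1+N_n)$ vertices. Each leaf is of one of three types.

- It misses the past. Then $\varphi_n$ is trivial on it.
- It meets the past and misses the future. Then $\varphi_n=\xi$ on it.
- It is a mixed single site $x$. Then $\varphi_n(x)$ is the ordered product of the lamp letters executed at $x$ up to time $n$.

Record the forest, the types of its leaves, the words at leaves of the third type, and $X_n$. This takes at most $C(\log(n+1)+N_n+V_n)$ bits. Together with $\xi$, the record determines $w_n$.

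Given $\varepsilon>0$, let $Q_n(\xi)$ be the set of elements decoded from records of at most $\varepsilon n$ bits. Then $|Q_n(\xi)|\le2^{\varepsilon n+1}\le e^{\varepsilon n}$ for large $n$. Lemma 4 and Markov's inequality give $\mathbb P(w_n\in Q_n(\xi))\ge1/2-o(1)$. Proposition 1 proves Theorem A. ∎

## 5. Proof of Theorem B

The steps of our walk have levels. A step of level $k$ writes a random *noise*, and a *key* which makes it possible to remove that noise. The noise of level $k+1$ hides the key of level $k$. At any finite time the highest key is exposed, and one can decode downwards. In the limit configuration, all the keys in this chain are hidden.

Decoding from the largest increment downwards appears in [FHTV, EK, CF]. Alpeev [A] used secret sharing to construct other boundary phenomena in infinite entropy.

### 5.1 Notation

Write $\Lambda(R)=[-R,R]^d\cap\mathbb Z^d$. Let $t_1,\dots,t_d\in G$ be the standard generators projecting to the unit vectors $e_1,\dots,e_d$. Put $t^v=t_1^{v_1}\cdots t_d^{v_d}$.

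Let $a=t_1t_2t_1^{-1}t_2^{-1}$ in $S_{d,2}$, and let $a$ be a nontrivial lamp at the origin in $A\wr\mathbb Z^d$. Let $q$ be the order of $a$ if it is finite, and let $q=2$ otherwise. For finitely supported $\psi:\mathbb Z^d\to\mathbb Z$ put
$$[\psi]=\prod_v\big(t^va(t^v)^{-1}\big)^{\psi(v)}.$$
The factors commute. We use three elementary facts.

**(F1)** The configuration of $[\psi]$ is supported in $\operatorname{supp}\psi+\Lambda(1)$ and determines $\psi\bmod q$. Indeed, in $S_{d,2}$ its first coordinate at $v$ is $\psi(v)-\psi(v-e_2)$, and $\psi$ has finite support.

**(F2)** A step $[\psi]t^J$ made from position $x$ multiplies the configuration by that of $[\psi(\cdot-x)]$. In $S_{d,2}$ it also adds the flow of the *jump path* from $x$ to $x+J$. This path runs parallel to $e_1$, then to $e_2$, and so on.

**(F3)** If $\psi\ge0$ has total mass $N$ and is supported in $z+\Lambda(R)$, then
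$$|[\psi]|\le C(|z|+R+N+RN^{1-1/d}).$$
To see this, divide the cube into about $N$ equal subcubes and visit the support by going through adjacent subcubes in turn. Insert the required copies of $a$, and then retrace the tour backwards.

### 5.2 The measure

Fix a large integer $k_0$. The constants below do not depend on $k$ or $k_0$. For $k\ge k_0$ set
$$p_k=4^{-k^2},\qquad R_k=2^{k^2}(k!)^3,\qquad D_k=k^2R_k,\qquad m_k=4^{k^2}(k!)^8,\qquad b_k=m_k/k^3.$$
Put $z_k=10R_ke_2$ and $W_k=z_k+\Lambda(4R_k)$. The *windows* $W_k$ are pairwise disjoint, and $W_k\subset\Lambda(14R_k)$.

Since $d\ge3$, we have $R_k^d/m_k\to\infty$. Choose $m_k$ disjoint cubes in $\{1,\dots,R_k\}^d$, called *cells*, of a common volume $v_k\ge cR_k^d/m_k$. Put $\rho_k=k^3/v_k$.

Choose a map
$$h_k:(\mathbb Z/q)^{\Lambda(2R_k)}\to\{0,1\}^{m_k}$$
that takes different values on distinct words at Hamming distance at most $2b_k$. Greedy colouring provides such a map, since a Hamming ball of radius $2b_k$ has size at most
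$$(q|\Lambda(2R_k)|)^{2b_k}\le e^{Cm_k/k}\le2^{m_k}.$$
Consequently:

$(*)$ *A word is determined by its $h_k$-value together with any word that differs from it in at most $b_k$ places.*

This is the usual colouring argument for coding with side information [W].

A **step of level $k$** is sampled as follows.

1. If $k>k_0$, the *noise* $P$ has independent Poisson$(\rho_{k-1})$ values on $\Lambda(2R_k)$ and vanishes elsewhere. The *message* is $s=h_k(P\bmod q)$. If $k=k_0$, take $P=0$ and let $s$ be uniform on $\{0,1\}^{m_k}$.
2. The *key* $K$ has $K(0)=1$. On the $i$-th cell it has independent Poisson$(\rho_k)$ values, conditioned on their sum being $s_i$ modulo $q$. Given $s$, the cells are independent of one another and of $P$. The key vanishes elsewhere.
3. The *jump* $J$ is uniform on $\Lambda(D_k)$ and independent of $(P,s,K)$.

The increment is
$$[P(\cdot-z_k)+K(\cdot-z_{k+1})]\,t^J.$$

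A **step of level $0$** is uniform on the standard symmetric generating set together with $e$. Let $\mu$ choose level $k\ge k_0$ with probability $p_k$, and level $0$ otherwise. Its support generates $G$ as a semigroup. We work on a probability space that carries all these auxiliary variables for every step.

**Moments.** Before conditioning, the mass in a cell is Poisson$(k^3)$. For large $k$, each residue modulo $q$ has probability at least $1/(2q)$. So the expected mass of a key is at most $Ck^3m_k$. The expected mass of a noise is at most $Ck^3m_{k-1}(R_k/R_{k-1})^d$. Both bounds are $4^{k^2+o(k^2)}$.

The quantities $R_k$, $R_{k+1}$ and $D_k$ are all $2^{k^2+o(k^2)}$. By (F3) and Jensen's inequality, a level $k$ increment has expected length at most
$$2^{(3-2/d)k^2+o(k^2)}=p_k^{-1/\alpha_d+o(1)}.$$
A second application of Jensen's inequality gives, for $\alpha<\alpha_d$,
$$\sum_g\mu(g)|g|^\alpha\le1+\sum_kp_k^{\,1-\alpha/\alpha_d+o(1)}<\infty.$$
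The configurations therefore stabilize, by Lemmas 2 and 3.

### 5.3 A typical path

Let $\tau_k$ be the time of the first step of level at least $k$, and put $Y_k=X_{\tau_k-1}$. Consider the following conditions.

- **(G1)** Step $\tau_k$ has level exactly $k$, and $X_n\in\Lambda(R_k)$ for all $0\le n<\tau_k$.
- **(G2)** $X_n\notin\Lambda(30R_k)$ for all $n\ge\tau_k$.
- **(G3)** No step of level $k$, except possibly the first, writes in $\Lambda(14R_k)$.
- **(G4)** The first coordinate of $X_{\tau_k}$ and the second coordinate of $Y_{k+1}$ exceed $15R_k$ in absolute value.
- **(G5)** The keys of level $k$ written before $\tau_{k+1}$ have total mass at most $b_{k+1}$.

**Lemma 5.** *For each $k\ge k_0$, these five conditions hold with probability at least $1-Ck^{-2}$.*

*Proof.* **(G1).** Step $\tau_k$ has level greater than $k$ with probability at most $\sum_{j>k}p_j/p_k\le Ck^{-2}$. The displacements of the steps of level less than $k$, summed up to time $n\wedge\tau_k$, form a martingale. Its second moment is at most
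$$\mathbb E\tau_k\cdot\Big(1+d\sum_{k_0\le j<k}p_jD_j^2\Big)\le Cp_k^{-1}\sum_{1\le j<k}j^4(j!)^6\le Ck^{-2}R_k^2.$$
The maximal inequality gives the required bound.

For the next two conditions we use a local estimate. A sum of $j$ independent uniform vectors in $\Lambda(D)$ has point probabilities at most $CD^{-d}j^{-d/2}$, uniformly in $D$. This is immediate for $j=1$, and follows for $j\ge2$ by integrating the $j$-th power of the modulus of the Dirichlet kernel in each coordinate.

Let $H_j$ be the starting position of the $(j+1)$-st step of level $k$. Let $E_j$ be a finite set given by a fixed function of that step's own data. Conditioning on everything except the first $j$ jumps of level $k$, and using $d\ge3$, gives
$$\sum_{j\ge1}\mathbb P(H_j\in E_j)\le CD_k^{-d}\,\mathbb E|E_1|.\tag{6}$$

**(G2).** Suppose step $\tau_k$ has level $k$, and stop at the first $n\ge\tau_k$ with $X_n\in\Lambda(30R_k)$. By the strong Markov property and the estimate for (G1), with conditional probability at least $1/2$ a later step of level $k$ starts in $\Lambda(31R_k)$. So (6) bounds the probability of such a visit by $C(R_k/D_k)^d\le Ck^{-2}$.

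**(G3).** A step of level $k$ writes within two cubes of side $O(R_k)$ and a path of length at most $dD_k$. There are at most $CD_kR_k^{d-1}$ starting positions from which this set meets $\Lambda(14R_k)$. So (6) gives the bound $C(R_k/D_k)^{d-1}\le Ck^{-2}$.

**(G4).** If step $\tau_k$ has level $k$, its jump is an independent summand of both $X_{\tau_k}$ and $Y_{k+1}$. The failure probability is then at most $CR_k/D_k=Ck^{-2}$.

**(G5).** By Wald's identity, the expected total mass is at most $Ck^3m_kp_k/p_{k+1}\le Ck^{-2}b_{k+1}$. Apply Markov's inequality. ∎

Let $\mathcal G$ be the event that (G1)–(G5) hold for all $k\ge k_0$. Take $k_0$ large enough that $\mathbb P(\mathcal G)\ge0.95$.

**Lemma 6.** *On $\mathcal G$, for each $k>k_0$, the only contributions ever written in $W_k$ are the keys of level $k-1$ written before $\tau_k$ and the noise of step $\tau_k$. These contributions lie entirely in $W_k$. The assertion about times before $\tau_k$ uses only (G1).*

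*Proof.* Containment follows from (G1) and (F1). By (G1), everything written before $\tau_k$, other than keys of level $k-1$, lies in $\Lambda(2R_k)$. This cube misses $W_k$.

A step of level less than $k$ writes within distance $11R_k$ of its starting position. After $\tau_k$, such steps miss $W_k$ by (G2). Steps of level $j\ge k$ other than $\tau_j$ miss $W_k$ by (G3).

It remains to consider the steps $\tau_j$ with $j\ge k$. The noise of such a step lies in $W_j$, and its key lies in $W_{j+1}$. Along the first leg of its jump path, the second coordinate equals that of $Y_j$. Its absolute value is at most $R_k$ if $j=k$, and exceeds $15R_{j-1}\ge15R_k$ if $j>k$. The second coordinates in $W_k$ lie in $[6R_k,14R_k]$, so this leg misses $W_k$. Along the other legs, the first coordinate exceeds $15R_j$ in absolute value by (G4). They too miss $W_k$. ∎

Let $\widehat K_k$ and $\widehat P_k$ be the key and noise of step $\tau_k$, translated to the positions where they are written. Let $\theta$ be the first bit of the message of step $\tau_{k_0}$.

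### 5.4 The Poisson boundary predicts $\theta$

We claim that on $\mathcal G$, for $k>k_0$, one can compute $\widehat K_{k-1}\bmod q$ from $\xi$ and $\widehat K_k\bmod q$.

The lexicographically least point in the support of $\widehat K_k\bmod q$ is $Y_k+z_{k+1}$. This locates the cells and the noise cube of step $\tau_k$. Summing over the cells gives the message of that step.

By Lemma 6 and (F1), the restriction of $\xi$ to $W_k$ determines $\widehat P_k+\Sigma$ modulo $q$, where $\Sigma$ is the sum of the keys of level $k-1$ written before $\tau_k$. By (G5), $\Sigma$ is nonzero at no more than $b_k$ sites. Property $(*)$ now recovers $\widehat P_k\bmod q$, and hence $\Sigma\bmod q$.

By (G1), $\widehat K_{k-1}$ is supported in $z_k+\Lambda(2R_{k-1})$. By (G2), the other keys of level $k-1$ miss this cube. Restricting $\Sigma$ to the cube proves the claim.

By downward induction, $\xi$ and any one $\widehat K_k\bmod q$ determine $\widehat K_{k_0}\bmod q$ on $\mathcal G$, and hence determine $\theta$.

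Fix $n$, and choose $k$ with $\mathbb P(\tau_k<n)\le0.05$. On $\mathcal G\cap\{\tau_k\ge n\}$, the first time $m\ge n$ at which $\varphi_m$ is nontrivial on $W_{k+1}$ is $\tau_k$. At that time its restriction to $W_{k+1}$ is the configuration of $[\widehat K_k]$. Also, $\xi$ is measurable with respect to $\mathcal T_n=\sigma(w_m:m\ge n)$.

Thus $\theta$ can be guessed from $\mathcal T_n$ with probability at least $0.9$. In other words,
$$\mathbb E\big|\mathbb E[\theta\mid\mathcal T_n]-\tfrac12\big|\ge0.4.$$
By reverse martingale convergence, the tail $\sigma$-field $\mathcal T=\bigcap_n\mathcal T_n$ satisfies
$$\mathbb E\big|\mathbb E[\theta\mid\mathcal T]-\tfrac12\big|\ge0.4.\tag{7}$$
Since $\mu(e)>0$, the tail and invariant $\sigma$-fields agree modulo null sets, by the zero–two law (see [KV]).

### 5.5 The limit configuration does not predict $\theta$

Consider two independent fields of independent Poisson$(\rho_k)$ variables on one cell. Their sum has total mass $N\sim\text{Poisson}(2k^3)$. Given the sum, the mass of the first field is binomial with parameters $N$ and $1/2$.

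Conditioning that mass to be $i$ modulo $q$ therefore multiplies the law of the sum by the density $f(N)/\mathbb E f(N)$, where
$$f(j)=\mathbb P\big(\operatorname{Bin}(j,\tfrac12)\equiv i \pmod q\big).$$
Fourier inversion on $\mathbb Z/q$ gives $|f(j)-1/q|\le\kappa^j$ for some $\kappa=\kappa(q)\in(0,1)$. Moreover, $\mathbb E\kappa^N=e^{-2(1-\kappa)k^3}$. So the conditioning changes the law of the sum by at most $Ce^{-ck^3}$ in total variation.

Put $\varepsilon_k=Cm_ke^{-ck^3}$. Since $m_k=e^{O(k^2)}$, we may take $k_0$ large enough that $\sum_{k\ge k_0}\varepsilon_k\le0.05$.

Let $\mathcal S$ be generated by the data of all steps, except the noises, messages and keys of the steps $\tau_k$. The event that (G1) holds for every $k$ belongs to $\mathcal S$ and has probability at least $0.95$. Condition on $\mathcal S$ and work on this event. The omitted data are then independent for different $k$, with the laws specified in §5.2. In particular, $\theta$ is a fair bit.

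Put $Z_k=\widehat K_k+\widehat P_{k+1}$. Then $\xi$ is a function of $\mathcal S$ and $(Z_k)_{k\ge k_0}$. This is immediate for flows, which add. It also holds for any lamp group $A$, because everything written in $W_{k+1}$ up to time $\tau_{k+1}$ is a power of $a$, by Lemma 6.

By (G1), the noise cube of step $\tau_{k+1}$ contains every cell of $\widehat K_k$. The intensity of that noise is $\rho_k$, the same as that of the key.

Condition further on the data of the steps $\tau_j$ for $j<k$, and on the noise and message of step $\tau_k$. This determines $\theta,Z_{k_0},\dots,Z_{k-1}$. By the one-cell estimate, the conditional law of $Z_k$ is within $\varepsilon_k$ of the law $\eta_k$ obtained by dropping the congruence conditions. The law $\eta_k$ depends only on $\mathcal S$.

By induction, the law of $(\theta,Z_{k_0},\dots,Z_k)$ given $\mathcal S$ is within $0.05$ of
$$\operatorname{Bernoulli}(\tfrac12)\otimes\eta_{k_0}\otimes\cdots\otimes\eta_k.$$
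The same bound holds for the infinite sequence, by approximation with cylinder events. Any guess of $\theta$ from $\xi$ therefore succeeds with probability at most $0.5+0.05+0.05=0.6$. Thus
$$\mathbb E\big|\mathbb E[\theta\mid\xi]-\tfrac12\big|\le0.1.$$
Comparison with (7) shows that $\xi$ is not the Poisson boundary. This proves Theorem B. ∎

## 6. Proof of Theorem C

Put $G=S_{d,\ell}$, $B=S_{d,\ell-1}$ and $B'=S_{d,\ell-2}$. Write $X_i,T_i$ for the positions and traces in $B$, and $X_i',T_i'$ for those in $B'$. Let $\mathcal B(R)$ be the ball of radius $R$ about the identity in $B$.

Each site $x\in B$ has its own flow $\phi_x$ on $B'$. We show that one value of this flow distinguishes past sites from future sites. This is a variant of the cut point method of [E].

**Two-sided flows.** For $d,j\ge2$ the group $S_{d,j}$ has exponential growth, because distinct positive words have distinct flows on $\mathbb Z^d$. Lemmas 2 and 3 therefore apply to $B'$, with $D=d/2$ in case 1 and with arbitrarily large $D$ in case 2.

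Almost surely every point of $B'$, and hence every point of $B$, lies in only finitely many traces. The flows stabilize, and the bi-infinite concatenation of the words for $(g_i)_{i\in\mathbb Z}$ has well-defined flows $\Psi$ on $B$ and $\Psi'$ on $B'$.

Both are almost surely nonzero. Indeed, $\{\Psi'=0\}$ is invariant under the shift of the increments, so it has probability zero or one. Suppose it has probability one. Then the flow of the steps $i\ge1$ is the negative of the independent flow of the steps $i\le0$. It is therefore almost surely a constant $\psi$. It follows that $g\psi=\psi$ for all $g\in\operatorname{supp}\mu$, and so for all $g\in G$. But an element with trivial image in $B'$ and nontrivial image in $B$ acts by adding a nonzero flow, a contradiction. The same argument applies to $\Psi$.

By countability, there are deterministic $y\in B$, $b\in B'$ and integers $m,R$ such that the following event $E$ has positive probability:

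- $\Psi(y)\ne0$ and $\Psi'(b)\neq0$;
- $y\notin T_i$ and $b\notin T_i'$ for every $i\notin(-m,m]$;
- $T_i\subset\mathcal B(R)$ for every $i\in(-m,m]$.

Let $E_n$ be this event for the shifted increments $(g_{n+i})_{i\in\mathbb Z}$. Then $\mathbb P(E_n)=\mathbb P(E)$.

**Separating past and future.** Suppose $n\ge m$ and $E_n$ holds. Then $\xi(X_ny)\ne0$.

A point $x\in T_i$, $i\ge1$, is represented by a prefix of the concatenated word that ends within step $i$. Hence $\phi_x(X_n'b)=0$ if $i\le n-m$, and $\phi_x(X_n'b)\ne0$ if $i>n+m$. The remaining traces lie in $X_n\mathcal B(R)$. So for every $x\notin X_n\mathcal B(R)$,
$$\varphi_n(x)=\begin{cases}\xi(x)&\text{if }\phi_x(X_n'b)=0,\\0&\text{otherwise.}\end{cases}\tag{8}$$

**Counting.** Choose an integer $\gamma\ge1$ with $\mathbb E L^{1/\gamma}<\infty$, and put $\Delta=n^{\gamma+2}$. With probability tending to one,
$$L_j\le\max(j,n)^\gamma\quad\text{for all }j\ge1.\tag{9}$$
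For large $n$, (9) implies $|w_n|\le\Delta$ and $X_ny\in\mathcal B(\Delta)$.

By Lemma 2 for $B$, the probability that (9) holds and some $T_j$ with $j>\Delta^4$ meets $\mathcal B(\Delta)$ is at most
$$C(2d+1)^\Delta\sum_{j>\Delta^4}j^\gamma e^{-cj^{1/3}}\longrightarrow0.$$
So with probability tending to one,
$$|\operatorname{supp}\xi\cap\mathcal B(\Delta)|\le\Delta^{4(\gamma+1)}.\tag{10}$$

If (10) fails, let $Q_n(\xi)$ be empty. Otherwise, list candidates for $w_n$ as follows. Choose $X_ny$ in $\operatorname{supp}\xi\cap\mathcal B(\Delta)$, which determines $X_n$ and $X_n'$. Choose the values of $\varphi_n$ on $X_n\mathcal B(R)$ from $\{-\Delta,\dots,\Delta\}^d$. Use (8) at all other sites.

The resulting set $Q_n(\xi)$ has size at most
$$\Delta^{4(\gamma+1)}(2\Delta+1)^{d|\mathcal B(R)|},$$
which is polynomial in $n$. It contains $w_n$ with probability at least $\mathbb P(E)-o(1)$. Proposition 1 proves Theorem C. ∎

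## References

[A] A. Alpeev, *Secret sharing on the Poisson–Furstenberg boundary*, preprint, 2024.

[CF] K. Chawla, J. Frisch, *Non-realizability of the Poisson boundary*, arXiv:2506.14029.

[CS] T. Coulhon, L. Saloff-Coste, *Isopérimétrie pour les groupes et les variétés*, Rev. Mat. Iberoamericana 9 (1993).

[E] A. Erschler, *Poisson–Furstenberg boundary of random walks on wreath products and free metabelian groups*, Comment. Math. Helv. 86 (2011), 113–143.

[EK] A. Erschler, V. Kaimanovich, *Arboreal structures on groups and the associated boundaries*, Geom. Funct. Anal. 33 (2023).

[FHTV] J. Frisch, Y. Hartman, O. Tamuz, P. Vahidi Ferdowsi, *Choquet–Deny groups and the infinite conjugacy class property*, Ann. of Math. 190 (2019).

[FS] J. Frisch, E. Silva, *The Poisson boundary of wreath products*, arXiv:2310.10160.

[FT] B. Forghani, G. Tiozzo, *Random walks of infinite moment on free semigroups*, arXiv:1712.00860.

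[K] V. Kaimanovich, *The Poisson formula for groups with hyperbolic properties*, Ann. of Math. 152 (2000), 659–692.

[KV] V. Kaimanovich, A. Vershik, *Random walks on discrete groups: boundary and entropy*, Ann. Probab. 11 (1983), 457–490.

[LP] R. Lyons, Y. Peres, *Poisson boundaries of lamplighter groups: proof of the Kaimanovich–Vershik conjecture*, J. Eur. Math. Soc. 23 (2021), 1133–1160.

[M] W. Magnus, *On a theorem of Marshall Hall*, Ann. of Math. 40 (1939).

[V] A. Vershik, *Geometry and dynamics on the free solvable groups*, arXiv:math/0006177.

[W] H. Witsenhausen, *The zero-error side information problem and chromatic numbers*, IEEE Trans. Inform. Theory 22 (1976).
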